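\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\htt}{ht}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

\title[Quantum variance of square-integrable observables]{The quantum variance formula for square-integrable observables on compact arithmetic surfaces}
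\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nelson found the harmonically weighted quantum variance of Hecke--Maass forms on compact arithmetic surfaces, for observables that are fixed Hecke eigenfunctions. We prove the asymptotic formula for every $K$-finite observable in $L^2$, with or without the weights. The exponent $2$ is critical: for observables on the surface, the formula holds uniformly and with a power saving on $L^p$ when $p>2$, and it fails when $p<2$. We also evaluate the smoothly truncated weighted variance with an error smaller than any power of $T$, in windows of length $T^{1/2+\eps}$ and for observables on the surface of frequency up to $T^{1/2-\eps}$. The proofs combine Nelson's theta identity with subconvexity and an almost orthogonality estimate for neighborhoods of closed geodesics.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

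\section{Introduction}

\subsection{Overview}
Let $\varphi_j$ be the orthonormal Hecke--Maass forms, of eigenvalues $1/4+t_j^2$, on an arithmetic surface of total measure one. The quantum variance of a mean-zero observable $\Psi$ is the limit of
\[
T^{-1}\sum_{0<t_j<T}|\langle \varphi_j\Psi,\varphi_j\rangle|^2 .
\]
Luo, Sarnak and Zhao \cite{LS2,Z,SZ} computed such limits on the modular surface. Nelson \cite{N} computed them on compact quaternionic surfaces, when $\Psi$ is a Hecke eigenfunction and the summands are weighted by $L(\ad\varphi_j,1)$.

Here we remove both restrictions from Nelson's theorem and find the largest Lebesgue space of observables on which it holds. One consequence is that, for \emph{every} measurable subset $\mathcal E$ of the surface,
\begin{equation}\label{eq:sets}
\sum_{0<t_j<T}\Big|\int_{\mathcal E}|\varphi_j|^2-\vol(\mathcal E)\Big|^2=c(\mathcal E)\,T+O(T^{1-\eta}),
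\end{equation}
where $c(\mathcal E)$ is explicit, and $\eta>0$ and the implied constant do not depend on $\mathcal E$.

\subsection{Setup and notation}
We work in the setting of \cite{N}. Thus $F$ is a totally real field of odd narrow class number, and $B$ is a quaternion division algebra over $F$ that splits at exactly one real place $\fq$. Let $S$ be its set of ramified finite primes, $\mathcal R$ a maximal order, and $\Gamma$ the image of $\mathcal R^\times$ in $G=\PGL_2(\R)$. Let $K$ be the image of $\mathrm O(2)$, and let $G^1,K^1$ be the identity components. Put
\[
\X=\Gamma\backslash G,\qquad \Y=\X/K^1,\qquad \vol(\X)=1.
\]
Adelically, $\X=\mathbf G(F)\backslash\mathbf G(\A)/J$. Here $\mathbf G=\mathrm{PB}^\times$, and $J$ is the product of the images $J_p$ of the $\mathcal R_p^\times$ with the compact groups $\mathbf G(F_v)$ at the real places $v\ne\fq$.

A subscript $0$ on a function space indicates mean zero. The space $L^2_0(\X)$ is the direct sum of a set $A_0$ of irreducible Hecke eigenspaces. We write $\Psi_\sigma$ for the component of $\Psi$ in $\sigma\in A_0$. The Casimir operator $\Omega$ acts on $\sigma$ by a scalar $\Omega_\sigma$. We put $\nu_\sigma=(1+|\Omega_\sigma|)^{1/2}$, and call the $\nu_\sigma$ with $\Psi_\sigma\neq0$ the \emph{frequencies} of $\Psi$.

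If $\pi\in A_0$ has a $K^1$-invariant unit vector $\varphi_\pi$, we write $\Omega_\pi=-1/4-t_\pi^2$. When $t_\pi>0$, its microlocal lift is
\[
\mu_\pi(\Psi)=\sum_{q\in\mathbb Z}\langle\varphi_0\Psi,\varphi_q\rangle,\qquad
\varphi_{\pm q}=\frac{X_\pm^q\varphi_\pi}{(\frac12+it_\pi)_q}\quad(q\ge0),\qquad
X_\pm=\frac12\begin{pmatrix}1&\pm i\\ \pm i&-1\end{pmatrix},
\]
where $(s)_q=s(s+1)\cdots(s+q-1)$. This makes sense for every $K$-finite integrable $\Psi$. For $\Psi$ on $\Y$, it equals $\int\Psi|\varphi_\pi|^2$.

A superscript $(S)$ on a finite $L$-function omits the Euler factors in $S$. Put $\iota_\pi=L^{(S)}(\ad\pi,1)$ and $c_B=2^{\#S}\zeta_F^{(S)}(2)$. Call $\sigma$ \emph{even} if its local root number at $\fq$ and its Hecke eigenvalues at the primes in $S$ all equal $1$. For even $\sigma$, set
\[
Q_\sigma(\Psi_1,\Psi_2)=\frac{c_B}{2\pi}L^{(S)}(\sigma,\tfrac12)\int_{\R^\times}\big\langle \mathrm{diag}(y,1)\Psi_{1,\sigma}^w,\Psi_{2,\sigma}^w\big\rangle\frac{dy}{|y|},
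\]
where $\Psi^w=\frac12(\Psi+w\Psi)$ and $w=\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$. Otherwise set $Q_\sigma=0$. We abbreviate $Q_\sigma(\Psi)=Q_\sigma(\Psi,\Psi)$. With $\lambda_\sigma$ the unitarily normalized Hecke eigenvalues and $|p|$ the absolute norm, put
\[
c_\sigma=\prod_{p\notin S}c_\sigma(p),\qquad c_\sigma(p)=(1-|p|^{-2})\Big(1-\frac{\lambda_\sigma(p)}{|p|^{3/2}+|p|^{1/2}}\Big).
\]

\subsection{Main result}
\begin{theorem}[Quantum variance of square-integrable observables]\label{thm:main}
For all $K$-finite $\Psi_1,\Psi_2\in L^2_0(\X)$,
\begin{align}
\lim_{T\to\infty}\frac1T\sum_{0<t_\pi<T}\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}&=\sum_{\sigma\in A_0}c_\sigma Q_\sigma(\Psi_1,\Psi_2),\label{eq:main1}\\
\lim_{T\to\infty}\frac1T\sum_{0<t_\pi<T}\iota_\pi\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}&=\sum_{\sigma\in A_0}Q_\sigma(\Psi_1,\Psi_2).\label{eq:main2}
\end{align}
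Both series converge absolutely.
\end{theorem}

\begin{remark}
Nelson's theorem \cite[Theorem 1 and \S6.6]{N} is \eqref{eq:main2} for $\Psi_i$ having finitely many nonzero components. We use it to identify the limits. The factor $c_\sigma$ is due to Sarnak and Zhao. For compact surfaces and eigenfunction observables, it is explained without a full proof in \cite[\S9.1]{N}.
\end{remark}

\begin{theorem}[The exponent $2$ is critical]\label{thm:p}\
\begin{enumerate}
\item[(i)] For each $p>2$ there is $\eta>0$ such that, for all $T\ge1$ and $\Psi\in L^p_0(\Y)$,
\[
\sum_{0<t_\pi<T}|\mu_\pi(\Psi)|^2=T\sum_\sigma c_\sigma Q_\sigma(\Psi)+O_p\big(T^{1-\eta}\|\Psi\|_{L^p}^2\big).
\]
\item[(ii)] The convergence in \eqref{eq:main1} is not uniform on the unit ball of $L^2_0(\Y)$.
\item[(iii)] There is a function $\Psi$, lying in $L^p_0(\Y)$ for every $1\le p<2$, such that $T^{-1}\sum_{0<t_\pi<T}|\mu_\pi(\Psi)|^2$ is unbounded as $T\to\infty$.
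\end{enumerate}
Parts (i) and (iii) also hold with the weights $\iota_\pi$ inserted and the factors $c_\sigma$ omitted.
\end{theorem}

Part (i), applied to $1_{\mathcal E}-\vol(\mathcal E)$, gives \eqref{eq:sets}.

\subsection{An evaluation to all orders}
For $\sigma$ with a $K^1$-invariant vector, put
\[
\omega_\sigma(t)=\frac{t\sinh(2\pi t)}{2\pi^2}\prod_{\pm,\pm}\Gamma\Big(\frac14\pm it\pm\frac{it_\sigma}2\Big).
\]
Stirling's formula gives $\omega_\sigma(t)\ll1+t$ for $t>0$, and
\begin{equation}\label{eq:stirling}
\omega_\sigma(t)=1+O(\nu_\sigma^2/t^2)\qquad(t\ge\nu_\sigma).
\end{equation}

\begin{theorem}[Smoothly truncated variance]\label{thm:exact}
Fix $\eps,A>0$. Let $v$ be a smooth function supported in $[T/2,3T]$, with $v^{(m)}\ll_m T^{-m(1/2+\eps)}$ for all $m\geq0$. If the frequencies of $\Psi\in L^2_0(\Y)$ are at most $T^{1/2-\eps}$, then
\[
\sum_{t_\pi>0}v(t_\pi)\,\iota_\pi|\mu_\pi(\Psi)|^2=\sum_\sigma Q_\sigma(\Psi)\int_0^\infty v(t)\omega_\sigma(t)\,dt+O(T^{-A}\|\Psi\|_{L^2}^2).
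\]
\end{theorem}

\begin{remark}
For fixed $\Psi\in C_0^\infty(\Y)$, the larger frequencies contribute $O(T^{-A})$. Hence \eqref{eq:main2} holds for such $\Psi$ with error $O(T^{-1/2+\eps})$, and its variant with a fixed smooth dyadic cutoff holds with error $O(T^{-2})$. The rate proved in \cite{N} is an unspecified power of $T$. Remark 2 there suggests that $T^{-1/2}$ is the best possible rate for smooth cutoffs. For observables on $\Y$, the convergence is in fact faster.
\end{remark}

\subsection{A uniform inequality}
Theorem \ref{thm:main} rests on the following bound. Since it is used in a density argument, no unbounded factor may be lost in it.

\begin{theorem}\label{thm:sieve}
Fix $q_0\ge0$. For $T\ge1$ and all $\Psi\in L^2_0(\X)$ with $K^1$-weights in $[-q_0,q_0]$,
\[
\sum_{0<t_\pi<T}(1+\iota_\pi)|\mu_\pi(\Psi)|^2\ll T\|\Psi\|_{L^2}^2 .
\]
\end{theorem}

\subsection{Outline of the proof}
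Nelson's identity expresses the weighted variance through integrals $\int|\theta|^2|h|^2$ on $\SL_2$, where $\theta$ is an elementary theta function and $h$ is a ternary theta lift of $\Psi$. His error term involves Sobolev norms of $h$, which grow with the frequencies of $\Psi$. We estimate these integrals differently, in three ranges of frequencies.

For low and middle frequencies, a Casimir identity shows that $h$ varies slowly along horocycles, so we may average $|\theta|^2$ along them. At low frequencies, Poisson summation shows that this average is constant to all orders wherever $h$ is not negligible. This gives Theorem \ref{thm:exact}. At middle frequencies an upper bound suffices.

At frequencies near $T$, the function $h$ can concentrate in the cusp, where $\theta$ is large. Its Fourier coefficients there are integrals of $\Psi$ over thin neighborhoods of closed geodesics. We show that these neighborhoods are almost orthogonal, over all discriminants and all widths at once. Any subconvex bound for $L(\sigma,1/2)$ covers the remaining heights. The estimate has a saving in the discriminant, and this saving lets us remove the weights without loss.

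\subsection{Related work}
On the modular surface, Luo and Sarnak \cite{LS1} bounded the variance of smooth observables by $T^{1+\eps}$. Upper bounds in short windows, down to length $T^{1/5}$, are proved there in \cite{J,KY,WWZ}.

Besides \cite{N}, we borrow the following ideas. Norms of theta kernels were bounded by counting quaternions on Siegel domains in \cite{KS,KNS}. The partial Fourier transform of $|\theta|^2$ is used as in \cite{N2}. Our treatment of intersecting bands follows C\'ordoba \cite{C}, and Lemma \ref{lem:height} is an inequality of the type used in \cite{EMM}. The approximation of $\iota_\pi^{-1}$ by short Dirichlet polynomials follows \cite{L,SZ}.

\part{Theta lifts of rough observables}

\section{General notation}
Throughout, $T$ is large and $\Psi\in L^2_0(\X)$ has weights in $[-q_0,q_0]$. An unadorned norm is an $L^2$-norm. The fixed numbers $\eps$ and $A$ are arbitrarily small and large, respectively. \emph{Negligible} means $O(T^{-A})$ when $\|\Psi\|=1$. Exponents $C$ may change from line to line, but do not depend on $A$ or on the integer $j$ of Lemma \ref{lem:test}. We fix a smooth even $\chi:\R\to[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and a nonzero $W\in C_c^\infty(\R_{>0})$.

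We use three known estimates. First, $\nu_\pi^{-\eps}\ll\iota_\pi\ll\nu_\pi^\eps$ (see \cite[\S4.3.3]{N}). Second, the Satake parameters at $p$ are at most $|p|^{7/64}$ in size \cite{BB}. Third, by \cite[Theorem 1.1]{MV} we may fix $0<\delta<1/10$ with
\begin{equation}\label{eq:subconvex}
L^{(S)}(\sigma,\tfrac12)\ll\nu_\sigma^{1/2-4\delta}\qquad(\sigma\in A_0).
\end{equation}

On $M=M_2(\R)=B_\fq$ we use the coordinates
\[
x=\begin{pmatrix}x_0+x_2&x_3+x_1\\x_3-x_1&x_0-x_2\end{pmatrix},\qquad z=(x_2,x_3),\qquad \det x=x_0^2+E,\quad E=x_1^2-|z|^2 .
\]
The traceless subspace $M^0$ has coordinates $(x_1,z)$. We put $\Box=\partial_1^2-\partial_2^2-\partial_3^2$. For a function $\Phi$ on $M$ or $M^0$, and $U\ge1$, write
\[
\Phi_U(\dots,z)=U^2\Phi(\dots,Uz).
\]
A Schwartz function is \emph{bounded} if it ranges over a fixed bounded subset of the Schwartz space. Each estimate for bounded functions below uses only finitely many seminorms.

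Fix a nontrivial character $\psi$ of $\A/F$. Let $\rho$ denote the Weil representation for the reduced norm $\nr$ on $F$ or on the traceless subspace $B^0$. Put $n(b)=\left(\begin{smallmatrix}1&b\\&1\end{smallmatrix}\right)$ and $t(y)=\mathrm{diag}(y,y^{-1})$. In dimension $m$,
\[
\rho(n(b))\phi(x)=\psi(b\nr x)\phi(x),\qquad \rho(t(y))\phi(x)=|y|^{m/2}\phi(yx),
\]
up to roots of unity that we suppress. Real arguments $b,y$, and the rotations $k_\alpha\in\mathrm{SO}(2)$, are placed at $\fq$.

\section{Local preliminaries}

\subsection{Test functions}
For $f\in C_c^\infty(G)$, put $\mu(\pi(f),\Psi)=\sum_e\langle\pi(f)e\cdot\Psi,e\rangle$, where $e$ runs over an orthonormal basis of $\pi$. For $1\le V\le T$, let $\mathcal C_V$ be the class of smooth functions $\phi$ on $M$ that are supported in a fixed compact subset of $\{\det>0\}$ and in $|z|\ll V/T$, and that satisfy
\[
\partial_0^a\partial_1^b\partial_z^c\phi\ll_{a,b,c} T^{2+|c|}V^{a+b}.
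\]

\begin{lemma}\label{lem:test}
Fix $j\ge0$. Let $T^{1/2}\le\Delta\le T$ and $V=T^{1+\eps}/\Delta$. Let $u$ be real-valued and supported in $[T/4,4T]$, with $u^{(m)}\ll_m\Delta^{-m}$. There is $f\in C_c^\infty(G^1)$ with the following properties, where $\phi(x)=W(\det x)f(x)$.
\begin{enumerate}
\item[(i)] For $\pi\in A_0$, we have $\mu(\pi(f),\Psi)=u(t_\pi)\mu_\pi(\Psi)+O((T\nu_\pi)^{-A}\|\Psi\|)$. The main term is omitted unless $t_\pi>0$.
\item[(ii)] $\phi\in\mathcal C_V$, and $\phi=T^{-2j}\sum_{i=0}^jV^{2(j-i)}\Box^i\phi_i$ with $\phi_i\in\mathcal C_V$.
\item[(iii)] If $\Delta=T$, then $\phi=\Phi_T$ with $\Phi$ bounded.
\end{enumerate}
If $q_0=0$, then $f$ is bi-$K^1$-invariant.
\end{lemma}

\begin{proof}
Let $v$ be an even, complex-valued function whose restriction to $\R_{>0}$ has the same support and derivative bounds as $u$. Define $g,g_1,k$ by
\begin{equation}\label{eq:kernel}
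\begin{gathered}
g(r)=\frac{\chi(Tr/V)}{2\pi}\int_\R v(t)e^{irt}dt=2g_1\big(\sinh^2\tfrac r2\big),\\
k(\lambda)=-\frac2\pi\int_0^\infty g_1'(\lambda+\tau^2)\,d\tau .
\end{gathered}
\end{equation}
Regard $k$ as the function $k(|z|^2/\det x)$ on $G^1$. With the Haar measure induced by hyperbolic area, its Selberg transform $\hat k$ is the Fourier transform of $g$ \cite[\S1.8]{Iw}. Thus $\hat k(t)=v(t)+O((T+|t|)^{-A})$ for real $t$. Also $\hat k(t)\ll T^{-A}$ for complex $t$ with $|t|\le1$, since $\hat k$ is the convolution of $v$ with an entire function that decays rapidly beyond the scale $T/V\le T^{1-\eps}$.

The kernel $k$ is supported within distance $2V/T$ of $K^1$. By spherical inversion, its derivatives of order $m$ on $G^1$ are $O(T^{2+m})$. The chain rule, applied to $k(|\zeta|^2)$ with $\zeta=z/\sqrt{\det x}$, shows that $W(\det)k\in\mathcal C_V$. If $\Delta=T$, then $T^{-1}g(r/T)$ is even and bounded. By \eqref{eq:kernel}, $T^{-2}k(\lambda/T^2)$ is then bounded in $\mathcal S([0,\infty))$, so $W(\det)k$ has the form (iii).

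For $|q|\le q_0$, let $k_q$ be the kernel attached to
\[
v(t)=\frac{T^{|q|+2j}u(t)}{(\frac12-it)_{|q|}(-\frac14-t^2)^j}\qquad(t>0).
\]
Let $Z_q$ be the formal adjoint of $X_{\pm}^{|q|}$, the sign being that of $q$. Set
\[
f=\sum_{|q|\le q_0}T^{-|q|-2j}\,\Omega^j(k_q*Z_q).
\]
Up to the stated error, $\pi(f)$ is the operator $e\mapsto u(t_\pi)\sum_{|q|\le q_0}\langle e,\varphi_q\rangle\varphi_0$. This gives (i).

Lie algebra elements act by linear vector fields on $M$ that annihilate $\det$. After division by $T$, any linear vector field preserves both $\mathcal C_V$ and the class in (iii). This proves (iii) and the first claim in (ii). Finally, the Laplacian $\partial_0^2+\Box$ of the form $\det$ has angular part proportional to $\Omega$ in polar coordinates. Hence
\[
W(\det)\,\Omega f'=(\partial_0^2+\Box)\big(W_1(\det)f'\big)+W_2(\det)f'
\]
for all $f'$, with $W_1,W_2\in C_c^\infty(\R_{>0})$ depending only on $W$. Iterating $j$ times gives the second claim in (ii).
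\end{proof}

\subsection{Rotations in the Weil representation}
\begin{lemma}\label{lem:rot}
Consider Schwartz functions on $M^0$.
\begin{enumerate}
\item[(i)] If $\Phi$ is bounded and $\ell=(U^2\sin^2\alpha+U^{-2}\cos^2\alpha)^{1/2}$, then
\[
\rho(k_\alpha)\Phi_U(x_1,z)\ll U\ell^{-1}(1+|x_1|+|z|/\ell)^{-A}.
\]
\item[(ii)] If $r\ge1$, $\phi$ is supported in $|x|\ll r$, and $\partial^m\phi\ll_m r^{|m|}$, then $\rho(k_\alpha)\phi(x)\ll r^4(1+|x|/r)^{-A}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Factor $\rho=\rho_1\otimes\rho_2$ according to the variables $x_1$ and $z$. Then $\Phi_U=U(1\otimes\rho_2(t(U)))\Phi$. By the Iwasawa decomposition, $k_\alpha t(U)=n(b)t(1/\ell)k_{\alpha'}$ for some $b,\alpha'$. Since $(\rho_1(k_\alpha)\otimes\rho_2(k_{\alpha'}))\Phi$ is bounded, (i) follows.

For (ii), the unitary operator $\rho(k_\alpha)$ conjugates $x_i$ and $\partial_i$ into linear combinations of $x_i,\partial_i$ with bounded coefficients. Hence $\|x^m\partial^{m'}\rho(k_\alpha)\phi\|\ll r^{3/2+|m|+|m'|}$. Now apply the Sobolev inequality.
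\end{proof}

\subsection{A local integral}
\begin{lemma}\label{lem:local}
For bounded $\Phi\in\mathcal S(M^0)$, $U\ge1$ and $\sigma\in A_0$,
\[
\int_G\langle\Ad(g)\Phi_U,\Phi_U\rangle\langle g\Psi_\sigma,\Psi_\sigma\rangle\,dg\ll U\nu_\sigma^{-1}\|\Psi_\sigma\|^2 .
\]
\end{lemma}
\begin{proof}
Write $g=k_1\,\mathrm{diag}(e^r,1)\,k_2$ with $k_i\in K$ and $r>0$. Then $dg$ is proportional to $\sinh r\,dr\,dk_1\,dk_2$. Only finitely many $\sigma\in A_0$ are not tempered for $G$, and the weights of $\Psi$ are bounded. Hence $\langle g\Psi_\sigma,\Psi_\sigma\rangle\ll e^{-cr}\|\Psi_\sigma\|^2$ for a fixed $c>0$.

The action of $K$ commutes with $\Phi\mapsto\Phi_U$. The diagonal element acts by a hyperbolic rotation $(x_1,x_3)\mapsto(x_1',x_3')$. Take $p=Ux_3$ and $p'=Ux_3'$ as variables. Up to a constant, we get $\langle\Ad(g)\Phi_U,\Phi_U\rangle=U\beta/\sinh r$, where
\begin{gather*}
\beta=\int\Phi'(x_1',x_2,p')\overline{\Phi''(x_1,x_2,p)}\,dx_2\,dp\,dp',\\
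x_1=\frac{p'-p\cosh r}{U\sinh r},\qquad x_1'=\frac{p'\cosh r-p}{U\sinh r},
\end{gather*}
and $\Phi',\Phi''$ are $K$-translates of $\Phi$. The operator $\sinh r\,\partial_r$ sends $x_1$ to $-x_1'$ and $x_1'$ to $-x_1$. So $\beta$ stays $O(1)$ under any fixed number of applications of $\sinh r\,\partial_r$ and of the angular derivatives $\partial_{k_1},\partial_{k_2}$. This already proves the lemma when $\nu_\sigma\le2$.

Otherwise split the integral using $\chi(\nu_\sigma r)$. The part near $r=0$ is $O(U\nu_\sigma^{-1}\|\Psi_\sigma\|^2)$. In the other part, write $\Psi_\sigma=\Omega_\sigma^{-1}\Omega\Psi_\sigma$ and integrate by parts, using
\[
\Omega=\partial_r^2+\coth r\,\partial_r+(\sinh r)^{-2}(\partial_{k_1}^2+\partial_{k_2}^2-2\cosh r\,\partial_{k_1}\partial_{k_2}).
\]
The result is $\ll U\nu_\sigma^{-2}\|\Psi_\sigma\|^2\int_{1/\nu_\sigma}^\infty(1+r^{-2})e^{-cr}dr$, as required.
\end{proof}

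\section{Global preliminaries}

\subsection{Heights and lattice sums}
Give $[\SL_2]=\SL_2(F)\backslash\SL_2(\A)$ its probability measure. Let $\htt(s)$ be the largest value of $|y|$ in an Iwasawa decomposition $\gamma s=n(x)t(y)k$ with $\gamma\in\SL_2(F)$. By reduction theory, $[\SL_2]$ is covered by a Siegel set $\mathfrak F$ of elements
\[
s=n(x)\,t(y)\,k_\alpha\,\kappa .
\]
Here $x$ lies in a bounded fundamental domain for $\A/F$, $y\gg1$ is real, and $\kappa$ lies in a fixed compact set with trivial component at $\fq$. On $\mathfrak F$ we have $\htt(s)\asymp y$, and the measure is $y^{-3}dx\,dy\,d\alpha\,d\kappa$ for a finite measure $d\kappa$.

Let $\mathcal V$ be one of $F,F^2,B^0$, with a fixed lattice. Consider a function $\phi^\fq$ on the points of $\mathcal V$ over the adeles away from $\fq$. We say that it has \emph{level $N$} if it is the product of a bounded archimedean function and a function on the finite adeles with the following properties. It is $O(N^C)$, and for some positive integer $m\ll N^C$ it is supported on $m^{-1}$ times the completed lattice and invariant under $m$ times it. This notion is preserved by partial Fourier transforms and by fixed compact sets of the groups that act.

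If $\phi^\fq$ has level $N$, $r>0$, and $\phi_\fq(x)\ll_A(1+|x|/r)^{-A}$ for all $A$, then
\begin{equation}\label{eq:lattice}
\sum_{0\ne\gamma\in\mathcal V}|\phi_\fq(\gamma)\phi^\fq(\gamma)|\ll_A(N^Cr)^A\qquad(A\ge\dim\mathcal V).
\end{equation}
Indeed, count the nonzero $\gamma$ in the support that have size at most $rZ$ at $\fq$ and at most $Z\geq1$ at the other real places. By the product formula, there are $O((N^CZ^Cr)^{\dim\mathcal V})$ of them, and none unless $N^CZ^Cr\gg1$. Now sum over dyadic $Z$.

\begin{lemma}\label{lem:height}
For fixed $\varkappa\in\mathcal S(\R)$ and all $a\ge1$,
\[
\int_\R|\varkappa(x)|\htt\big(s\,n(x)t(a)^{-1}\big)\,dx\ll1+\htt(s)\frac{\log 2a}{a}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal N(s,r)$ count the nonzero row vectors $\xi\in F^2$ such that $\xi s$ has length at most $r$ at $\fq$ and lies in a fixed compact neighborhood of $0$ away from $\fq$. We have $\xi n(x)t(y)=(y\xi_1,(x\xi_1+\xi_2)/y)$. Counting $\xi_1=0$ and $\xi_1\neq0$ separately on $\mathfrak F$ gives
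\[
\mathcal N(s,r)\ll r^2+r\htt(s),\qquad \htt(s)\ll1+\mathcal N(s,1).
\]
Apply the second inequality to the integrand. A vector with $(\xi s)_\fq=\zeta$ contributes at most the integral of $|\varkappa|$ over those $x$ with $|\zeta_1|\le a$ and $|\zeta_2+x\zeta_1|\le1/a$. That integral is $\ll(1+a|\zeta|)^{-1}(1+|\zeta|/a)^{-3}$. The total is therefore
\[
\ll1+\sum_{r\ge1/a\text{ dyadic}}\frac{r^2+r\htt(s)}{ar\,(1+r/a)^{3}},
\]
which is the stated bound.
\end{proof}

\subsection{Theta functions}\label{sec:theta}
For $\phi'\in\mathcal S(\A)$ and $\phi''\in\mathcal S(B^0_\A)$, put
\[
\theta(s)=\sum_{\gamma\in F}\rho(s)\phi'(\gamma),\qquad
h(s)=\int_{\mathbf G(F)\backslash\mathbf G(\A)}\Psi(g)\sum_{\gamma\in B^0}\rho(s)\phi''(g^{-1}\gamma g)\,dg .
\]
These functions live on the metaplectic cover, but the products we integrate descend to $[\SL_2]$. The term $\gamma=0$ does not contribute to $h$, since $\Psi$ has mean zero. For data of level $N$, \eqref{eq:lattice} gives
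\begin{equation}\label{eq:crude}
\theta(s)\ll N^C\mathcal S(\phi'_\fq)\htt(s)^{1/2},\qquad h(s)\ll N^C\mathcal S(\phi''_\fq)\|\Psi\|,
\end{equation}
where $\mathcal S(\cdot)$ denotes fixed Schwartz seminorms. Note that $\htt$ is integrable on $[\SL_2]$.

To $\phi'\otimes\phi''\in\mathcal S(B_\A)$ attach $\Theta(s_1,s_2)=\theta(s_1)h(s_2)$, and extend by linearity and continuity. Our functions on $B_\A$ will have $x_0$ in a fixed compact set at every real place. Fourier series in these variables, multiplied by fixed cutoffs, express them as sums of pure tensors $\phi_n'\otimes\phi_n''$. The $\phi''_n$ inherit any support condition on the $B^0$-variable.

Suppose the component at $\fq$ is $\Phi_U$ with $\Phi$ bounded, and the other components are fixed. Then the $\phi_n'$ grow polynomially in $n$. Each $\phi''_n$ has the form $(\Phi_n)_U\otimes\phi_n^\fq$, and $\Phi_n\otimes\phi_n^\fq$ decays faster than any power of $n$. Upper bounds therefore reduce to a single pure tensor with bounded data. We write $h(\Phi_U,\Psi)$ for the lift attached to $\Phi_U\otimes\phi^\fq$, where $\Phi\in\mathcal S(M^0)$ is bounded and $\phi^\fq$ has level $1$.

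\subsection{Nelson's identities}
Let $\fd$ be a squarefree ideal prime to $S$. Let $\iota_\pi^\fd$ be $\iota_\pi$ with the Euler factors at $\fd$ also omitted, and put $c_\sigma(\fd)=\prod_{p\mid\fd}c_\sigma(p)$. Extend $\phi\in\mathcal S(M)$ to $B_\A$ by taking
\begin{itemize}
\item $W(\nr x)$ at the real places other than $\fq$,
\item $1_{\mathcal R_p^\times}$ at the primes that lie in $S$ or divide $\fd$, and
\item $1_{\mathcal R_p}$ at the other primes.
\end{itemize}
Call the resulting function of two variables $\Theta_\fd(\phi,\Psi)$.

\begin{proposition}[Nelson]\label{prop:nelson}
Let $f\in C_c^\infty(G^1)$ and $\Theta_\fd=\Theta_\fd(W(\det)f,\Psi)$. There are constants $0<b_\fd\ll|\fd|^C$ such that
\begin{align}
\sum_{\pi\in A_0}\iota_\pi^\fd|\mu(\pi(f),\Psi)|^2&=b_\fd\int_{[\SL_2]}|\Theta_\fd(s,s)|^2ds,\label{eq:V}\\
\sum_{\sigma\in A_0}c_\sigma(\fd)\mathcal M_\sigma&=b_\fd\iint_{[\SL_2]^2}|\Theta_\fd(s_1,s_2)|^2ds_1ds_2.\label{eq:M}
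\end{align}
Here $\mathcal M_\sigma=0$ unless $\sigma$ is even. For even $\sigma$, with $f^+(g)=\frac12(f(g)+f(g^{-1}))$,
\[
\mathcal M_\sigma=c_BL^{(S)}(\sigma,\tfrac12)\int_G\langle\Ad(g)f^+,f^+\rangle\langle g\Psi_\sigma,\Psi_\sigma\rangle\,dg\ \ge0 .
\]
Moreover, $\Theta_1(s,s)=\sum_\pi\mu(\pi(f),\Psi)\mathcal J_\pi(s)$. The $\mathcal J_\pi$ are orthogonal on $[\SL_2]$. Each lies in the Jacquet--Langlands lift of $\pi$, and is spherical at the primes outside $S$ where $\psi$ is unramified.
\end{proposition}

\begin{proof}
We specialize \cite[Proposition 2 and the lemmas of \S5.4]{N}. As the set of exceptional places, take the real places, $S$, and the primes dividing $\fd$. At those other than $\fq$, take the test function $e_v=\vol(J_v)^{-1}1_{J_v}$. As Kirillov vector, take $|y|W(y)$ at the real places and $1_{\mathcal O_p^\times}$ at the finite ones.

Nelson's formulas contain an integral over $y\in\A^\times/F^\times\A^{\times2}$ and sums over $\tau\in F^\times/F^{\times2}$. Since the narrow class number is odd, we may represent $y$ in $\prod_p\mathcal O_p^\times$, and our data are invariant under this group. Only totally positive $\tau$ with even valuations contribute. Such $\tau$ are squares, again because the narrow class number is odd. So only $y=\tau=1$ remains.

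By \cite[\S5.2.3]{N}, each $p\mid\fd$ multiplies the main term by
\[
\frac{1-|p|^{-2}}{L_p(\sigma,\frac12)}\int_{\PGL_2(F_p)}\langle\Ad(g)e_p,e_p\rangle\,\mathsf s(g)\,dg ,
\]
where $\mathsf s$ is the normalized spherical function of $\sigma_p$. Each double coset of $J_p$ has mass one for $\langle\Ad(g)e_p,e_p\rangle\,dg$. So the integral is $\sum_{m\ge0}\mathsf s_m$, where $\mathsf s_m=\mathsf s(\mathrm{diag}(\varpi^m,1))$ for a uniformizer $\varpi$. Now
\[
\mathsf s_0=1,\qquad\mathsf s_1=\frac{\lambda_\sigma(p)}{|p|^{1/2}+|p|^{-1/2}},\qquad\mathsf s_{m+1}=\frac{\lambda_\sigma(p)}{|p|^{1/2}}\mathsf s_m-\frac{\mathsf s_{m-1}}{|p|}.
\]
The sum is thus $L_p(\sigma,\frac12)(1+\mathsf s_1-\lambda_\sigma(p)|p|^{-1/2})$, and the factor is $c_\sigma(p)$.

The cited identities concern finite sums of eigenfunctions. For fixed $f$ they extend to our $\Psi$ by continuity, using \eqref{eq:crude}.
\end{proof}

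\subsection{Norms of ternary lifts}
\begin{proposition}\label{prop:norm}
We have $\|h(\Phi_U,\Psi)\|^2\ll U\sum_\sigma\nu_\sigma^{-1/2-4\delta}\|\Psi_\sigma\|^2$.
\end{proposition}
\begin{proof}
We use the Rallis inner product formula \cite{GT}, in the form \cite[\S4.7.2]{N}. It says that the lifts of distinct $\Psi_\sigma$ are orthogonal. It also says that the squared norm of the lift of $\Psi_\sigma$ is a constant times
\[
L^{(S')}(\sigma,\tfrac12)\int_{\mathbf G(F_{S'})}\langle\Ad(g)\phi'',\phi''\rangle\langle g\Psi_\sigma,\Psi_\sigma\rangle\,dg,
\]
where $S'$ is a finite set of places outside which all data are unramified. We may take $S'$ independent of $\sigma$, and the integral factors over $S'$. At each place other than $\fq$ the local factor is $O(1)$. Indeed, either the group is compact, or the two matrix coefficients are $O(\Xi^2)$ and $O(\Xi^c)$, where $\Xi$ is the Harish-Chandra function and $c>0$ is fixed (\cite[\S3.1]{N}, \cite{BB}). Lemma \ref{lem:local} and \eqref{eq:subconvex} finish the proof.
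\end{proof}

\section{Ternary lifts in the cusp}

\subsection{Almost orthogonality of bands}
Fix an orthogonal basis of $B^0$ over $F$ and an $\mathcal O_F$-lattice $\Lambda\subset B^0$. Using the place $\fq$, regard $\gamma\in B^0$ as a vector in Euclidean $\R^3$. For $P,Z\ge1$, let $\Lambda(P,Z)$ consist of the nonzero $\gamma\in\Lambda$ with $|\gamma|\le P$ whose coordinates are at most $Z$ in size at the other real places. On the unit sphere, define the bands
\[
\mathcal B(\gamma,\eta)=\{e\in\mathbb S^2:|e\cdot\gamma|\le\eta\}.
\]
For $D\in F^\times$ and $\Psi^*\in L^2(\mathbb S^2)$, put
\[
\Sigma_D(P,Z,\eta)=\sum_{\gamma\in\Lambda(P,Z),\ \nr\gamma=D}\ \int_{\mathcal B(\gamma,\eta)}\Psi^* .
\]

\begin{lemma}\label{lem:bands}
For $\eta_0>0$, with $\eta$ running over the integral powers of $2$,
\[
\sum_{\eta\le\eta_0}\eta^{-1}\sum_D|\Sigma_D(P,Z,\eta)|^2\ll Z^CP^\eps\big(P^{2/3}+\eta_0P^2\big)\|\Psi^*\|^2 .
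\]
\end{lemma}
\begin{proof}
In this proof, implied constants may contain factors $Z^C$. By the product formula, distinct elements of $\Lambda(\infty,2Z)\cup\{0\}$ are at distance $\gg1$. For the same reason, $|\gamma\times\gamma'|\gg1$ when two of them are not parallel. Also, uniformly in $D$ and $P'\geq1$,
\begin{equation}\label{eq:reps}
\#\{\gamma\in\Lambda(P',Z):\nr\gamma=D\}\ll P'^{\,1+\eps}.
\end{equation}
To see this, choose the first coordinate in $O(P')$ ways. The other two coordinates represent a given number by a fixed anisotropic binary form. The divisor bound and the unit theorem in the associated quadratic extension allow $O(P'^{\,\eps})$ solutions.

Let $\mathsf k_{D,\eta}=\eta^{-1/2}\sum_{\nr\gamma=D}1_{\mathcal B(\gamma,\eta)}$, with $\gamma\in\Lambda(P,Z)$. By Schur's test for the Gram matrix, it suffices to show that for each $D$ and $\eta\le\eta_0$,
\[
\sum_{D'}\sum_{\eta'\le\eta_0}\langle\mathsf k_{D,\eta},\mathsf k_{D',\eta'}\rangle\ll P^\eps(P^{2/3}+\eta_0P^2).
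\]
Expand the left side as a sum over $\eta'$ and over pairs $\gamma,\gamma'\in\Lambda(P,Z)$ with $\nr\gamma=D$.

\emph{Pairs that are not parallel.} The two bands meet in area $O(\eta\eta'/|\gamma\times\gamma'|)$. One sees this by enclosing the cone over the intersection in a parallelepiped. For $r\ge1$, the $\gamma'$ with $|\gamma\times\gamma'|\le r|\gamma|$ lie in a cylinder of radius $r$ and length $2P$, so there are $O(Pr^2)$ of them. Hence
\[
\sum_{\gamma'}|\gamma\times\gamma'|^{-1}\ll P+\sum_{1\le r\le 2P\text{ dyadic}}\frac{Pr^2}{r|\gamma|}\ll\frac{P^2}{|\gamma|}.
\]
By \eqref{eq:reps}, $\sum_\gamma|\gamma|^{-1}\ll P^\eps$. Since $\sum_{\eta'}(\eta\eta')^{1/2}\ll\eta_0$, these pairs contribute $O(\eta_0P^{2+\eps})$.

\emph{Parallel pairs.} The area is now $\ll\min(\eta/|\gamma|,\eta'/|\gamma'|)$, and
\[
\sum_{\eta'}(\eta\eta')^{-1/2}\min(\eta/|\gamma|,\eta'/|\gamma'|)\ll(|\gamma||\gamma'|)^{-1/2}.
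\]
Let $l(\gamma)$ be the least length of an element of $\Lambda(\infty,2Z)$ on the line $F\gamma$. The $\gamma'$ on that line are $l(\gamma)$-separated from each other and from $0$. So $\sum_{\gamma'}|\gamma'|^{-1/2}\ll P^{1/2}/l(\gamma)$.

Each line contains at most two $\gamma$ of norm $D$. Among the $\gamma$ with $|\gamma|\le P'$, those with $l(\gamma)\le P'^{1/3}$ therefore satisfy
\[
\sum l(\gamma)^{-1}\ll\sum_{\gamma_0\in\Lambda(P'^{1/3},2Z)}|\gamma_0|^{-1}\ll P'^{\,2/3}.
\]
By \eqref{eq:reps}, the others satisfy $\sum l(\gamma)^{-1}\ll P'^{\,2/3+\eps}$. The parallel pairs thus contribute $\ll\sum_{P'}(P/P')^{1/2}P'^{\,2/3+\eps}\ll P^{2/3+\eps}$, where $1\le P'\le 2P$ is dyadic.
\end{proof}

\subsection{The cusp estimate}
For $h=h(\Phi_U,\Psi)$, write $h(n(x)t(y)k_\alpha\kappa)=\sum_D\psi(Dx)h_D(y,\alpha,\kappa)$. Since $B$ is a division algebra, only $D\in F^\times$ occur.

\begin{proposition}\label{prop:cusp}
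Let $y_0\asymp U^{1/2+\delta}$ and $X\ge0$. Then
\begin{equation}\label{eq:cusp}
\int_{\mathfrak F,\ y\ge y_0}y\sum_{|\mathrm N_{F/\mathbb Q}D|\ge X}|h_D|^2\,ds\ll U(1+X)^{-\delta}\|\Psi\|^2 .
\end{equation}
For each $p>2$ there is $\delta_p>0$ such that the left side is also $O(U^{1-\delta_p}\|\Psi\|_{L^p}^2)$.
\end{proposition}
\begin{proof}
Cover $\mathbf G(F)\backslash\mathbf G(\A)$ by $G_0\times J$, with $G_0\subset G^1$ compact. For $g\in G_0$, the $x_1$-coordinate of $g^{-1}\gamma g$ is $e(g)\cdot\gamma$, where $|e(g)|\asymp1$. The map $gK^1\mapsto e(g)/|e(g)|$ is the radial projection of a sheet of a hyperboloid, hence a diffeomorphism onto an open subset of $\mathbb S^2$. The pushforward of $1_{G_0}|\Psi|\,dg$ thus has a density $\Psi^*$ with $\|\Psi^*\|_{L^p}\ll\|\Psi\|_{L^p}$ for all $p\ge2$.

For dyadic $Y\ge y_0/2$ and dyadic $P>0$, consider the part of $\mathfrak F$ where
\[
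Y\le y<2Y,\qquad PY\le\ell<2PY,
\]
with $\ell$ as in Lemma \ref{lem:rot}. It is empty unless $(UY)^{-1}\ll P\ll U/Y$. The angles $\alpha$ in it have measure $O(PY/U)$, so this part has measure $O(P/(UY))$.

Away from $\fq$, the Schwartz function confines $\gamma$ to a fixed lattice $\Lambda$ and decays rapidly at the real places. At $\fq$, Lemma \ref{lem:rot}(i) gives the amplitude $y^{3/2}U/\ell$, with rapid decay beyond $|x_1|\le1/Y$ and $|z|\le P$. Hence, for a fixed power $c$ of $2$,
\[
h_D\ll\frac{UY^{1/2}}P\sum_{Z\ge1\text{ dyadic}}Z^{-A}\,\Sigma_D\big(cZ\max(P,1),\,Z,\,cZ/Y\big).
\]
If $P<1$, we may keep only the $Z$ with $1/P\ll Z^C$. Indeed, $P\gg Y^{-3}$, so the vectors that occur satisfy $Z^{-C}\ll|\gamma|\ll Z(P+1/Y)\ll ZP^{1/3}$.

By Cauchy--Schwarz in $Z$, this part contributes to the left side of \eqref{eq:cusp} at most a constant times
\[
\frac UP\sum_ZZ^{-A}\,Y\sum_D\Sigma_D\big(cZ\max(P,1),Z,cZ/Y\big)^2 .
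\]
Sum over $Y$ first, using Lemma \ref{lem:bands} with $\eta=cZ/Y$. For $P\ge1$, the term indexed by $(P,Z)$ becomes
\[
\ll UZ^{C-A}P^\eps\big(P^{-1/3}+P/y_0\big)\|\Psi^*\|^2\ll UZ^{C-A}P^{-3\delta}\|\Psi^*\|^2 .
\]
Here we used $P\ll U^{1/2-\delta}$, which gives $P/y_0\ll U^{-2\delta}\ll P^{-4\delta}$. The terms with $P<1$ together obey the same bound as the term $P=1$, since $1/P\ll Z^C$.

For $P\geq1$, only $D$ with $|\mathrm N_{F/\mathbb Q}D|\ll Z^CP^2$ occur. Summing over $P$ and $Z$ gives \eqref{eq:cusp}.

For the last claim, the bands occurring for given $(P,Z)$ cover an area $O(Z^CP^3/y_0)$. Restrict $\Psi^*$ to their union before applying Lemma \ref{lem:bands}. By H\"older's inequality, $\|\Psi^*\|^2$ may then be replaced by $(Z^CP^3/y_0)^\beta\|\Psi\|_{L^p}^2$, with $\beta=\min(\delta/2,1-2/p)$. The sum over $P$ still converges, so we may take $\delta_p=\beta/2$.
\end{proof}

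\section{Estimates for weighted variance sums}
Let $u,\Delta,V,f,\phi$ be as in Lemma \ref{lem:test}, with $j$ large in terms of $A$ and $\eps$. Put
\[
\mathcal V_\fd(\Psi)=\sum_{t_\pi>0}\iota_\pi^\fd\,u(t_\pi)^2|\mu_\pi(\Psi)|^2,\qquad\mathcal V=\mathcal V_1 .
\]
For $|\fd|\le T$, Lemma \ref{lem:test}(i) shows that $\mathcal V_\fd(\Psi)$ differs negligibly from \eqref{eq:V}.

\subsection{Slow variation along horocycles}
\begin{lemma}\label{lem:loc}
Suppose that the frequencies of $\Psi$ are at most $R$, where $V\le R\le T^{1-\eps}$. Put
\[
U=RT^\eps,\qquad a=T/U,\qquad\phi^\sharp=\chi(a^2E)\phi .
\]
For $|\fd|\le T$, replacing $\phi$ by $\phi^\sharp$ changes the right sides of \eqref{eq:V} and \eqref{eq:M} negligibly.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the Euler operator on $M^0$, and let $\Omega$ now act on functions on $M^0$ through $\Ad$. Then $\Omega$ commutes with $\mathcal H$, with $\Box$ and with functions of $E$. The polar coordinate identity $E\Box=\mathcal H(\mathcal H+1)-\Omega$ gives
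\[
E^i\Box^i=\prod_{m=0}^{i-1}\big((\mathcal H-2m)(\mathcal H-2m+1)-\Omega\big)=\sum_{m=0}^i\Omega^m\,\mathsf p_{i,m}(\mathcal H),
\]
with $\deg\mathsf p_{i,m}\le2(i-m)$. Put $\chi_i(\tau)=(1-\chi(\tau))\tau^{-i}$. By Lemma \ref{lem:test}(ii),
\[
\phi-\phi^\sharp=T^{-2j}\sum_{m\le i\le j}V^{2(j-i)}a^{2i}\,\Omega^m\big[\chi_i(a^2E)\,\mathsf p_{i,m}(\mathcal H)\phi_i\big].
\]
The operator $V^{-1}\mathcal H$ preserves $\mathcal C_V$. So any fixed seminorm of the bracket is $O(T^CV^{2(i-m)})$.

The lift is unchanged when $G$ acts on both of its arguments at once. Therefore $\Theta_\fd(\Omega^m\phi_*,\Psi)=\Theta_\fd(\phi_*,\Omega^m\Psi)$ for any $\phi_*$. Also $\|\Omega^m\Psi\|\le R^{2m}\|\Psi\|$. By \eqref{eq:crude},
\[
\Theta_\fd(\phi-\phi^\sharp,\Psi)(s_1,s_2)\ll T^C(aR/T)^{2j}\htt(s_1)^{1/2}\|\Psi\| .
\]
Since $aR/T=T^{-\eps}$, the lemma follows.
\end{proof}

Fix $\varkappa\in\mathcal S(\R)$ with $\int\varkappa(x)\psi_\fq(\lambda x)\,dx=1$ for $|\lambda|\le4$. Let $h_1,h_2$ be ternary lifts whose data at $\fq$ are supported in $|E|\le2a^{-2}$. Since $n(x)$ acts on the data by multiplication by $\psi_\fq(xE)$, we have
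\begin{equation}\label{eq:reproduce}
h_1\overline{h_2}(s)=\int_\R\varkappa(x)\,h_1\overline{h_2}\big(s\,n(-a^2x)\big)\,dx .
\end{equation}

\subsection{Low frequencies}
\begin{proposition}\label{prop:low}
Suppose that $\Delta\ge T^{1/2+5\eps}$ and that the frequencies of $\Psi$ are at most $T^{1/2-4\eps}$. There is $\eta_1>0$, depending on $\eps$ but not on $A$, such that for $|\fd|\le T^{\eta_1}$,
\[
\mathcal V_\fd(\Psi)=\sum_\sigma c_\sigma(\fd)\mathcal M_\sigma+O(T^{-A}\|\Psi\|^2).
\]
\end{proposition}
\begin{proof}
Let $\|\Psi\|=1$ and $N=|\fd|$. Apply Lemma \ref{lem:loc} with $R=T^{1/2-4\eps}$, so that $U/a=T^{-6\eps}$. On the support of $\phi^\sharp$ we have $|x_1|+|z|\ll1/a$ and $x_0^2=\det x-E\asymp1$.

Expand into pure tensors as in \S\ref{sec:theta}. At $\fq$, the Fourier modes with $|n|>U$ are negligible, because $V\le UT^{-\eps}$. The finite places require $O(N^C)$ tensors, each of level $N$. The function $\theta$ is unchanged when $\phi'(x)$ is replaced by $\phi'(-x)$. So we may assume that each $\phi'_\fq$ is supported in a fixed compact subset of $\R_{>0}$, with $m$-th derivative $O(U^m)$.

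Given two such tensors, put $\mathcal F=\theta_1\overline{\theta_2}$ and $\mathcal G=h_1\overline{h_2}$. By Proposition \ref{prop:nelson}, it suffices to show that $\int\mathcal F\mathcal G-\int\mathcal F\int\mathcal G$ is negligible. By \eqref{eq:reproduce}, this difference equals
\begin{equation}\label{eq:diff}
\int_{[\SL_2]}\Big(\mathcal F^\varkappa-\int\mathcal F\Big)\mathcal G,\qquad\text{where }\mathcal F^\varkappa(s)=\int_\R\varkappa(x)\mathcal F(s\,n(a^2x))\,dx .
\end{equation}
Put $r=U^{1/2}$ and $b=ar$. We estimate both factors at $s\,t(b)^{-1}$, for $s\in\mathfrak F$.

The function $\phi''_\fq(x/b)$ is supported in $|x|\ll b/a=r$. Its derivatives of order $m$ are $O(T^2r^m)$, since $T/b=r$. Lemma \ref{lem:rot}(ii) and \eqref{eq:lattice} give
\begin{equation}\label{eq:G}
\mathcal G(s\,t(b)^{-1})\ll T^Cy^3(N^Cr/y)^{2A}.
\end{equation}

For the other factor, introduce the partial Fourier transform
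\[
\mathcal P(\xi_1,\xi_2)=\int_\A\phi_1'\Big(\frac{\xi_1+\tau}2\Big)\overline{\phi_2'\Big(\frac{\xi_1-\tau}2\Big)}\psi(\tau\xi_2)\,d\tau .
\]
It intertwines $\rho\otimes\overline\rho$ with the linear action of $\SL_2(\A)$ on row vectors. By Poisson summation, $\mathcal F(s)=\sum_{\xi\in F^2}\mathcal P(\xi s)$; compare \cite{N2}. The component $\mathcal P_\fq$ is supported in $\xi_1\asymp1$, and $\partial_1^m\mathcal P_\fq\ll U^m(1+|\xi_2|/U)^{-A}$. In particular $\mathcal P(0)=0$, so Siegel's mean value formula gives $\int\mathcal F=\int_{\A^2}\mathcal P$.

The average $\mathcal F^\varkappa$ is obtained by replacing $\mathcal P_\fq$ with
\[
\mathcal P_\fq^\varkappa(\xi)=\frac1{a^2\xi_1}\int_\R\varkappa\Big(\frac{\tau-\xi_2}{a^2\xi_1}\Big)\mathcal P_\fq(\xi_1,\tau)\,d\tau ,
\]
which has the same integral. Since $U\le a^2$,
\[
\partial_1^m\partial_2^{m'}\mathcal P_\fq^\varkappa\ll U^ma^{-2m'}(1+|\xi_2|/a^2)^{-A}.
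\]
Its symplectic Fourier transform is therefore $\ll T^C(1+a^2|\xi_1|+|\xi_2|/U)^{-A}$. At the point $\xi t(b)^{-1}=(\xi_1/b,b\xi_2)$, this bound becomes $T^C(1+a|\xi|/r)^{-A}$.

Apply Poisson summation on $F^2$; the symplectic Fourier transform commutes with $\SL_2(\A)$. The zero term is $\int\mathcal F$. For the other terms, note that $t(y)^{-1}s$ lies in a fixed compact set, so $s$ shrinks lengths at $\fq$ by at most a factor $O(y)$. By \eqref{eq:lattice},
\[
\mathcal F^\varkappa(s\,t(b)^{-1})-\int\mathcal F\ll T^C(N^Cry/a)^{2A-3}.
\]
Multiplying by \eqref{eq:G}, the powers of $y$ cancel. The integrand in \eqref{eq:diff} is thus $O(T^C(N^CU/a)^{2A})$ everywhere. Take $\eta_1$ so small that $N^C\le T^\eps$. Since $A$ is arbitrary, the integrand is negligible.
\end{proof}

\subsection{Middle frequencies}
\begin{proposition}\label{prop:mid}
Let $\Delta=T$ and $\eps<\delta/10$. If the frequencies of $\Psi$ lie in $[T^{1/4},2T^{1-\delta}]$, then $\mathcal V(\Psi)\ll T^{1-\delta/2}\|\Psi\|^2$.
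\end{proposition}
\begin{proof}
At the cost of a factor $\log T$, we may assume that the frequencies lie in $[R/2,R]$, with $T^{1/4}\le R\ll T^{1-\delta}$. Let $\|\Psi\|=1$ and apply Lemma \ref{lem:loc}. With $\phi=\Phi_T$, we have
\[
\phi^\sharp=a^{1/2}\big(1\otimes\rho(t(a))\big)\Phi^\flat_U,\qquad
\Phi^\flat(x_0,x_1,z)=\Phi(x_0,x_1/a,z)\,\chi(x_1^2-|z|^2/U^2).
\]
The function $\Phi^\flat$ is bounded, because $|x_1|\ll1+|z|$ on its support. Expand it into pure tensors, and let $h$ be the ternary lift attached to one term of $\Phi^\flat_U$. The data of $h$ are supported in $|E|\le2$.

By \eqref{eq:crude}, we must bound $a\int\htt(s\,t(a)^{-1})|h(s)|^2ds$. Apply \eqref{eq:reproduce} with $1$ in place of $a$, and then Lemma \ref{lem:height}. This gives the bound
\[
\ll a\|h\|^2+(\log T)\int\htt\cdot|h|^2 .
\]
Proposition \ref{prop:norm} gives $\|h\|^2\ll UR^{-1/2-4\delta}$. Split the last integral at height $U^{1/2+\delta}$ and use Proposition \ref{prop:cusp}. It is $\ll U^{1/2+\delta}\|h\|^2+U\ll RT^{2\eps}$. The total is $O(TR^{-1/2}+RT^{3\eps})$, which suffices.
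\end{proof}

\subsection{High frequencies}
Let $S_1$ consist of $S$ and the primes where $\psi$ ramifies.

\begin{proposition}\label{prop:high}
Let $\Delta=T$, and suppose that the frequencies of $\Psi$ are at least $T^{1-\delta}$.
\begin{enumerate}
\item[(i)] We have $\mathcal V(\Psi)\ll T\|\Psi\|^2$. For $p>2$, also $\mathcal V(\Psi)\ll T^{1-\delta_p}\|\Psi\|_{L^p}^2$.
\item[(ii)] For squarefree $\fn$ prime to $S_1$ with $|\fn|\le T^{\delta/4}$,
\[
\sum_{t_\pi>0}\iota_\pi\lambda_\pi(\fn^2)\,u(t_\pi)^2|\mu_\pi(\Psi)|^2\ll T|\fn|^{-\delta/3}\|\Psi\|^2 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\|\Psi\|=1$, $y_0=T^{1/2+\delta}$ and $\Theta(s)=\Theta_1(s,s)$. Then $\Theta$ is a rapidly convergent sum of products $\theta\cdot h(\Phi_T,\Psi)$. By \eqref{eq:crude} and Proposition \ref{prop:norm}, for $L\ge1$,
\begin{equation}\label{eq:bulk}
\int_{\htt\le Ly_0}|\Theta|^2\ll Ly_0\,T^{1-(1-\delta)(1/2+4\delta)}\le LT^{1-2\delta}.
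\end{equation}
Together with Proposition \ref{prop:cusp}, this proves (i).

For (ii), put $\Theta'=\sum_\pi\lambda_\pi(\fn^2)\mu(\pi(f),\Psi)\mathcal J_\pi$. By Proposition \ref{prop:nelson}, the sum in question is $b_1\langle\Theta',\Theta\rangle$ up to a negligible error. By (i) and the bound $\lambda_\pi(\fn^2)\ll|\fn|^{1/2}$, we have $\|\Theta'\|^2\ll|\fn|T$. By \eqref{eq:bulk}, the heights at most $|\fn|y_0$ contribute $O(|\fn|T^{1-\delta})$, which is acceptable.

For the larger heights, use Iwasawa coordinates with $y\in\A^\times$ and $k$ in the standard maximal compact subgroup. Let $\Theta_D(y,k)$ be the $D$-th Fourier coefficient of $x\mapsto\Theta(n(x)t(y)k)$. The remaining contribution is a constant times
\begin{equation}\label{eq:unfold}
\int_{\substack{y\in\A^\times/F^\times\\|y|>|\fn|y_0}}\int_k\sum_{D\in F^\times}\Theta'_D(y,k)\overline{\Theta_D(y,k)}\,dk\,\frac{d^\times y}{|y|^2}.
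\end{equation}
Let $\fm$ be the part prime to $S_1$ of the fractional ideal of $Dy^2$. The corresponding coefficient of $\mathcal J_\pi$ vanishes unless $\fm$ is integral. It then equals $\lambda_\pi(\fm)|\fm|^{-1/2}$ times a factor that involves only the real places and $S_1$. For $\fe\mid\fn^2$, let $\beta_\fe$ be an idele, supported at the primes dividing $\fn$, that generates $\fn\fe^{-1}$. The Hecke relations give
\begin{equation}\label{eq:hecke}
\Theta'_D(y,k)=\sum_{\fe\mid(\fm,\fn^2)}|\beta_\fe|^{-1}\Theta_D(\beta_\fe y,k).
\end{equation}
Each map $\Theta_D(y,k)\mapsto|\beta_\fe|^{-1}\Theta_D(\beta_\fe y,k)$ is an isometry for the measure $|y|^{-2}d^\times y\,dk$. Also $|\beta_\fe y|>y_0$ on the domain of \eqref{eq:unfold}.

On $\mathfrak F$, each $\theta$ equals its constant term, which is $O(y^{1/2})$, plus $O(y^{-A})$. Moreover $|\fm|\ll|\mathrm N_{F/\mathbb Q}D|$ there, since the $D$ that occur have bounded denominators. So Proposition \ref{prop:cusp} has the following consequence. For $1\le X\le T$, the coefficients of $\Theta$ with $|\fm|\ge X$ have total squared norm $O(TX^{-\delta})$ on $|y|>y_0$.

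In \eqref{eq:unfold}, the term $\fe$ of \eqref{eq:hecke} pairs the ideals $\fm$ and $\fm\fn^2\fe^{-2}$. Their product is divisible by $\fn^2$, so one of them has norm at least $|\fn|$. By Cauchy--Schwarz, each $\fe$ contributes $O(T|\fn|^{-\delta/2})$. The divisor bound completes the proof.
\end{proof}

\part{Application to quantum variance}

\section{Proofs of main results}

\subsection{The weighted inequality}\label{sec:weighted}
Write $\Psi=\Psi^{\rm lo}+\Psi^{\rm mid}+\Psi^{\rm hi}$, where
\[
\Psi^{\rm lo}=\sum_{\nu_\sigma\le T^{1/4}}\Psi_\sigma,\qquad\Psi^{\rm hi}=\sum_\sigma\big(1-\chi(\nu_\sigma/T^{1-\delta})\big)\Psi_\sigma .
\]
Take $\Delta=T$, and $u=1$ on $[T,2T]$. By \eqref{eq:M} and Proposition \ref{prop:norm},
\begin{equation}\label{eq:Mbound}
\mathcal M_\sigma\ll T\nu_\sigma^{-1/2}\|\Psi_\sigma\|^2 .
\end{equation}
Propositions \ref{prop:low}, \ref{prop:mid} and \ref{prop:high} now show that $\mathcal V$ is $O(T\|\Psi\|^2)$ on each of the three pieces. The finitely many $\pi$ with $t_\pi=O(1)$ contribute $O(\|\Psi\|^2)$. Summing over dyadic intervals gives
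\begin{equation}\label{eq:weighted}
\sum_{0<t_\pi<T}\iota_\pi|\mu_\pi(\Psi)|^2\ll T\|\Psi\|^2 .
\end{equation}

Now fix $\sigma$ and take $u(t)=u_0(t/T)$ with $u_0$ fixed. Proposition \ref{prop:low} applied to $\Psi_\sigma$, together with Nelson's theorem, gives
\begin{equation}\label{eq:Mlimit}
\lim_{T\to\infty}T^{-1}\mathcal M_\sigma=Q_\sigma(\Psi)\int u_0^2 .
\end{equation}
Combining this with \eqref{eq:Mbound}, we get
\begin{equation}\label{eq:Qbound}
0\le Q_\sigma(\Psi)\ll\nu_\sigma^{-1/2}\|\Psi_\sigma\|^2 .
\end{equation}

\subsection{Removing the arithmetic weights}
For squarefree $\fn$ prime to $S$, put $\beta_\pi(\fn)=\prod_{p\mid\fn}\beta_\pi(p)$, where
\begin{equation}\label{eq:beta}
\beta_\pi(p)=L_p(\ad\pi,1)^{-1}-1=-(|p|^{-1}-|p|^{-2})\lambda_\pi(p^2)-|p|^{-3}.
\end{equation}

\begin{lemma}\label{lem:weights}
Fix a finite set $S'\supseteq S$ of primes and $0<\eta<1/8$. There is $\eta'>0$ such that, for $u$ as in Lemma \ref{lem:test},
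\begin{multline*}
\sum_{t_\pi>0}\frac{\iota_\pi\,u(t_\pi)^2|\mu_\pi(\Psi)|^2}{L^{(S')}(\ad\pi,1)}\\
=\sum_\fn\chi\Big(\frac{|\fn|}{T^\eta}\Big)\sum_{t_\pi>0}\iota_\pi\beta_\pi(\fn)u(t_\pi)^2|\mu_\pi(\Psi)|^2+O(T^{1-\eta'}\|\Psi\|^2),
\end{multline*}
where $\fn$ runs over the squarefree ideals prime to $S'$.
\end{lemma}
\begin{proof}
A quadratic character that twists the Jacquet--Langlands lift of an element of $A_0$ into the same or another such lift is unramified at every finite place. It is therefore trivial. So the adjoint lifts $\ad\pi$ are cuspidal on $\mathrm{GL}_3$ \cite{GJ} and distinct \cite{R}. Their conductors are $O(T^2)$ when $t_\pi\asymp T$.

We use the following consequence of the zero density theorems of \cite{BTZ,HT}. Consider the cuspidal representations of $\mathrm{GL}_3(\A)$ with trivial central character and conductor at most $\mathcal Q$. Their $L$-functions together have $O(\mathcal Q^{C\alpha})$ zeros in $\Re s\ge1-\alpha$, $|\Im s|\le\mathcal Q$.

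Fix $\alpha<1/10$ small. Then all but $O(T^{1/4})$ of the $\pi$ with $t_\pi\asymp T$ have $L(\ad\pi,s)\ne0$ for $\Re s\ge1-\alpha$, $|\Im s|\le T$. For these $\pi$, the Borel--Carath\'eodory and three circles theorems give $1/L(\ad\pi,s)\ll T^\eps$ for $\Re s\ge1-\alpha/2$, $|\Im s|\le T/2$.

The bound on Satake parameters shows that
\[
\sum_\fn\beta_\pi(\fn)|\fn|^{-s}=\frac{H_\pi(s)}{L^{(S')}(\ad\pi,1+s)},
\]
where the Euler product $H_\pi$ converges absolutely and is $O(1)$ for $\Re s\ge-1/10$, and $H_\pi(0)=1$. Apply Mellin inversion and shift the part of the contour with $|\Im s|\le T/2$ to $\Re s=-\alpha/2$. For nonexceptional $\pi$, we obtain
\[
\sum_\fn\chi(|\fn|/T^\eta)\beta_\pi(\fn)=L^{(S')}(\ad\pi,1)^{-1}+O(T^{-\alpha\eta/3}).
\]
By \eqref{eq:weighted}, these errors are acceptable.

For exceptional $\pi$, Sogge's bound $\|\varphi_\pi\|_{L^4}\ll T^{1/8}$ \cite{So} and elliptic regularity give $\|\varphi_q\|_{L^4}\ll T^{1/8}$ for $|q|\le q_0$. Hence $|\mu_\pi(\Psi)|^2\ll T^{1/2}\|\Psi\|^2$. The exceptional $\pi$ contribute $O(T^{3/4+\eta+\eps}\|\Psi\|^2)$ to either side.
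\end{proof}

We apply the lemma to $\Psi^{\rm lo}$, with $S'=S$ and $\eta<\eta_1$. Writing $\boldsymbol\mu$ for the M\"obius function, we have $\iota_\pi\beta_\pi(\fn)=\sum_{\fd\mid\fn}\boldsymbol\mu(\fn/\fd)\iota_\pi^\fd$. Suppose that $\Delta\ge T^{3/4}$. By Proposition \ref{prop:low}, the double sum in the lemma differs negligibly from
\[
\sum_{\nu_\sigma\le T^{1/4}}\mathcal M_\sigma\sum_\fn\chi(|\fn|/T^\eta)\prod_{p\mid\fn}(c_\sigma(p)-1).
\]
Since $c_\sigma(p)-1\ll|p|^{-3/2+7/64}$, the inner sum is $c_\sigma+O(T^{-\eta/4})$, and $c_\sigma\ll1$. The $\mathcal M_\sigma$ here are nonnegative, and their sum is $O(T\|\Psi\|^2)$ by Proposition \ref{prop:low} and \eqref{eq:weighted}. Thus, for some fixed $\eta'>0$,
\begin{equation}\label{eq:unwlow}
\sum_{t_\pi>0}u(t_\pi)^2|\mu_\pi(\Psi^{\rm lo})|^2=\sum_{\nu_\sigma\le T^{1/4}}c_\sigma\mathcal M_\sigma+O(T^{1-\eta'}\|\Psi\|^2).
\end{equation}

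\subsection{Proof of Theorem \ref{thm:sieve}}
It remains to bound the unweighted sum over $T\le t_\pi\le2T$ by $O(T\|\Psi\|^2)$. Take $u$ as at the start of \S\ref{sec:weighted}. For $\Psi^{\rm lo}$, use \eqref{eq:unwlow}. For $\Psi^{\rm mid}$, use Proposition \ref{prop:mid} and $\iota_\pi\gg T^{-\eps}$.

For $\Psi^{\rm hi}$, apply Lemma \ref{lem:weights} with $S'=S_1$ and $\eta=\delta/5$, noting that $\iota_\pi\asymp L^{(S_1)}(\ad\pi,1)$. Expand $\beta_\pi(\fn)$ by \eqref{eq:beta} and use Proposition \ref{prop:high}(ii). The result is
\[
\ll T\|\Psi\|^2\sum_{\fn_1,\fn_2}|\fn_1|^{-1-\delta/3}|\fn_2|^{-3}\ll T\|\Psi\|^2 .\qquad\qed
\]

\subsection{Proof of Theorem \ref{thm:main}}
By polarization we may take $\Psi_1=\Psi_2=\Psi$. Choose $q_0$ to bound its weights. By Theorem \ref{thm:sieve}, the Hermitian forms on the left are bounded on $L^2$, uniformly in $T\geq1$. By \eqref{eq:Qbound}, the series on the right converge absolutely and define bounded forms. So we may assume that $\Psi$ has finitely many nonzero components.

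Then \eqref{eq:main2} is Nelson's theorem. Also $\Psi=\Psi^{\rm lo}$ for large $T$, so \eqref{eq:unwlow} and \eqref{eq:Mlimit} give
\[
\frac1T\sum_{t_\pi>0}u_0(t_\pi/T)^2|\mu_\pi(\Psi)|^2\to\sum_\sigma c_\sigma Q_\sigma(\Psi)\int u_0^2 .
\]
Approximate $1_{[1,2)}$ from above and below by such $u_0^2$, and sum over dyadic intervals. This gives \eqref{eq:main1}. \qed

\subsection{Proof of Theorem \ref{thm:exact}}
We may assume that $v$ is real. Let $u_1$ be a smooth dyadic cutoff equal to $1$ on $[T/2,3T]$. Then $4v=(v+u_1)^2-(v-u_1)^2$, so it suffices to treat $u^2$ in place of $v$, with $u$ as in Lemma \ref{lem:test}. Take $q_0=0$. By Proposition \ref{prop:low}, with $\eps/5$ in place of $\eps$, it remains to show that
\begin{equation}\label{eq:Mexact}
\mathcal M_\sigma=Q_\sigma(\Psi)\int_0^\infty u(t)^2\omega_\sigma(t)\,dt+O(T^{-A}\|\Psi_\sigma\|^2).
\end{equation}

The function $f$ is bi-$K^1$-invariant, so it is invariant under inversion and under conjugation by $K$. Let $\mathsf P_t$ be the spherical function of parameter $t$. By the Plancherel formula, for $g\in G^1$ the inner product $\langle\Ad(g)f,f\rangle$ is a constant times
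\[
\int_0^\infty|\hat f(t)|^2\,\mathsf P_t(g)^2\,t\tanh(\pi t)\,dt .
\]
The archimedean triple product evaluation (\cite{W}, with \cite{Ic}) states that
\[
\int_{G^1}\mathsf P_{t_1}\mathsf P_{t_2}\mathsf P_{t_3}=c\,\frac{\prod_{\pm,\pm,\pm}\Gamma\big(\frac14+\frac i2(\pm t_1\pm t_2\pm t_3)\big)}{\prod_{m=1}^3\Gamma(\frac12+it_m)\Gamma(\frac12-it_m)}
\]
for real $t_m$, with $c$ constant. It extends analytically to $|\Im t_3|<1/2$.

Take $(t_1,t_2,t_3)=(t,t,t_\sigma)$. All the integrals converge absolutely, and we obtain $\mathcal M_\sigma=C_\sigma\int_0^\infty|\hat f|^2\omega_\sigma$, where $C_\sigma$ depends only on $\Psi_\sigma$. By construction, $\hat f(t)=u(t)+O((T+t)^{-A})$ for $t>0$. Comparing with \eqref{eq:Mlimit} and \eqref{eq:stirling} shows that $C_\sigma=Q_\sigma(\Psi)$. Now \eqref{eq:Mexact} follows from \eqref{eq:Qbound}. \qed

\subsection{Proof of Theorem \ref{thm:p}}
(i) It suffices to prove the corresponding formula for $T\le t_\pi<2T$. Smooth dyadic spectral cutoffs on $\Y$ are uniformly bounded on $L^p$, so $\|\Psi^{\rm hi}\|_{L^p}\ll\|\Psi\|_{L^p}$. By Propositions \ref{prop:mid} and \ref{prop:high}(i), the weighted sums for $\Psi^{\rm mid}$ and $\Psi^{\rm hi}$ are $O(T^{1-\eta}\|\Psi\|_{L^p}^2)$ for some $\eta>0$. So are the unweighted sums, since $\iota_\pi\gg T^{-\eps}$. By Cauchy--Schwarz and Theorem \ref{thm:sieve}, the cross terms also save a power of $T$.

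For $\Psi^{\rm lo}$, take $\Delta=T^{3/4}$, and choose $u_\pm$ with $u_-^2\le1_{[T,2T)}\le u_+^2$ and $\int u_\pm^2=T+O(\Delta)$. By \eqref{eq:unwlow}, \eqref{eq:Mexact} and \eqref{eq:stirling}, the sum is
\[
T\sum_{\nu_\sigma\le T^{1/4}}c_\sigma Q_\sigma(\Psi)+O(T^{1-\eta}\|\Psi\|^2).
\]
By \eqref{eq:Qbound}, completing the series costs $O(T^{7/8}\|\Psi\|^2)$. In the weighted case, use Proposition \ref{prop:low} instead of \eqref{eq:unwlow}.

(ii) Choose $\gamma_0\in B^0$ whose norm is negative at $\fq$. It acts on the hyperbolic plane $G/K$ as the reflection in a geodesic. Let $\mathcal T$ be the set of elements of $\mathbf G(F)$ that reverse orientation and lie in $J\gamma_0J$ away from $\fq$. It is a finite union of cosets of $\Gamma\cap G^1$.

Let $k$ be the kernel \eqref{eq:kernel}, with $\Delta=T$ and $v(t)=v_0(|t|/T)$ for a fixed nonzero $v_0\ge0$ supported in $[1,2]$. Apply the pretrace formula to the product of $1_{J\gamma_0J}$ and the right translate of $k$ by $\mathrm{diag}(-1,1)$. For $z$ in the hyperbolic plane, it gives
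\begin{equation}\label{eq:pretrace}
\sum_\pi\lambda_\pi\hat k(t_\pi)|\varphi_\pi(z)|^2+\text{constant}=\sum_{\gamma\in\mathcal T}k\big(\sinh^2\tfrac12d(z,\gamma z)\big).
\end{equation}
The numbers $\lambda_\pi$ are eigenvalues of a fixed bounded operator, so they are $O(1)$.

Choose a point on the axis of $\gamma_0$ that is fixed by no other element of $\mathcal T$ and by no nontrivial element of $\Gamma\cap G^1$. Near it, use coordinates $(l,\tau)$, where $l$ is arc length along the axis and $\tau$ is the hyperbolic sine of the signed distance from the axis. The area element is $dl\,d\tau$. For large $T$, the right side of \eqref{eq:pretrace} equals $k(\tau^2)$ on a fixed neighborhood of our point.

Let $I$ be a short fixed interval, $c>0$ a small constant, and
\[
\Psi_T(l,\tau)=1_I(l)\,(1_{[-1,1]}-1_{[2,4]})(cT\tau).
\]
Then $\Psi_T$ has mean zero and $\|\Psi_T\|_{L^p}\asymp T^{-1/p}$. Abel inversion in \eqref{eq:kernel} gives $\int_\R k(\tau^2)\,d\tau=g(0)/2\asymp T$. Also $k(\tau^2)\ll T^2(1+T|\tau|)^{-A}$. So for small $c$, integrating \eqref{eq:pretrace} against $\Psi_T$ gives
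\[
\Big|\sum_{T\le t_\pi\le2T}\lambda_\pi\hat k(t_\pi)\mu_\pi(\Psi_T)\Big|\gg T .
\]
By Weyl's law there are $O(T^2)$ terms. Cauchy--Schwarz now gives
\begin{equation}\label{eq:lower}
\sum_{T\le t_\pi\le2T}|\mu_\pi(\Psi_T)|^2\gg1\asymp T^{2/p}\|\Psi_T\|_{L^p}^2 .
\end{equation}
The unit vectors $\Psi_T/\|\Psi_T\|$ tend weakly to zero. By \eqref{eq:Qbound}, the form $\sum c_\sigma Q_\sigma$ is compact, so its values on them tend to zero. Comparing with \eqref{eq:lower} for $p=2$ proves (ii).

(iii) On the Fr\'echet space $\bigcap_{1\le p<2}L^p_0(\Y)$, consider the continuous seminorms
\[
\Psi\mapsto\Big(\frac1T\sum_{0<t_\pi<T}\min(1,\iota_\pi)|\mu_\pi(\Psi)|^2\Big)^{1/2}\qquad(T\ge1).
\]
If they were pointwise bounded, the Banach--Steinhaus theorem would bound them all by a constant times $\|\Psi\|_{L^p}$, for some $p<2$. This contradicts \eqref{eq:lower}, since $\iota_\pi\gg T^{-\eps}$ and $2/p>1$. \qed

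\section{Concluding remarks}
Several limitations remain. Observables on $\X$ are still assumed $K$-finite, and Theorems \ref{thm:p}(i) and \ref{thm:exact} are proved only for observables on $\Y$. We do not prove that the exponents $1/2$ in Theorem \ref{thm:exact} are optimal. The remainder $O(T^{1/2+\eps})$ that this theorem gives for the sharply truncated weighted sum is presumably not the true one. The upper bounds of \cite{KY,WWZ} on the modular surface suggest that shorter windows are accessible once one gives up an error smaller than every power.

\end{document}
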